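\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\n}{\mathbf n}
\newcommand{\T}{\mathsf T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Conformal Invariance of Spin Correlations\\ in Non-Integrable Quantum Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ferromagnetic transverse-field Ising ladders with any number of legs, a family that contains the spin-$S$ quantum Ising chain for every $S$. At the critical field, we prove that all space-time spin correlations in the ground state of the periodic system converge to those of the Ising conformal field theory. There is no small parameter, and the models have no known exact solution, no self-duality and no symmetry between space and time. The proof builds free fermions in the scaling limit from random currents, shows by a modular sum rule that they exhaust the spectrum, and identifies the spin field through a Riemann-type problem.
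\end{abstract}

\section{Introduction}

Let $J$ and $K$ be symmetric $d\times d$ matrices with non-negative entries, with $J$ positive semi-definite. The \emph{quantum Ising ladder} of length $L$ has the Hamiltonian
\[
H_L=-\sum_{x\in\Z/L\Z}\Big(\sum_{i,j}J_{ij}\sigma^{(3)}_{x,i}\sigma^{(3)}_{x+1,j}+\sum_{i<j}K_{ij}\sigma^{(3)}_{x,i}\sigma^{(3)}_{x,j}+h\sum_i\sigma^{(1)}_{x,i}\Big),
\]
where $\sigma^{(1)},\sigma^{(3)}$ are Pauli matrices. We assume that the interaction graph on $\Z\times\{1,\dots,d\}$ is connected. The case $d=1$ is the chain solved by Pfeuty~\cite{Pfe}. For $d=2S$, $J_{ij}=\frac14$ and $K=0$, the restriction to symmetric tensors is the spin-$S$ chain $-\sum S^{(3)}_xS^{(3)}_{x+1}-2h\sum S^{(1)}_x$. For $d\ge2$ the Jordan--Wigner transformation no longer gives a quadratic Hamiltonian.

Universality predicts that all these models have the same conformally invariant scaling limit at their critical field. For $d=1$, Li and Mahfouf~\cite{LM} proved conformal covariance of the spin correlations, following the work of Chelkak, Hongler and Izyurov on $\Z^2$~\cite{CHI}. Both proofs start from an exact lattice fermion. Without integrability, convergence theorems have been obtained for small perturbations of the classical model. They cover energy correlations~\cite{GGM}, the central charge~\cite{GM} and, for perturbations with the symmetries of the square, bulk spin correlations~\cite{OAI1}. At arbitrary coupling, Aizenman, Duminil-Copin, Tassion and Warzel~\cite{ADTW} showed that boundary correlations of classical finite-range models are asymptotically Pfaffian, without computing the limit.

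We determine the limit of the bulk spin correlations for every ladder (Theorem~\ref{thm:main}). The starting point is the \emph{emergent planarity} of~\cite{ADTW}: two long current paths that cross in the plane are connected with high probability. It yields quadratic identities between a torus and its double covers, and it makes the boundary spin of a cylinder a free fermion. Total positivity, which is known for planar models~\cite{Lis}, constrains the dispersion relation of this fermion. The main difficulty is to exclude other low-energy states. We do so with a sum rule that compares the transfer operators in space and in time.

Section~\ref{sec:model} collects the representations we use and Section~\ref{sec:results} states the results. Planarity is proved in Section~\ref{sec:planar}. Tori and cylinders are studied in Sections~\ref{sec:tori} and~\ref{sec:cyl}. The fermions are constructed in Section~\ref{sec:ferm}, and the sum rule is in Section~\ref{sec:sum}. Section~\ref{sec:main} identifies the spin field.

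\section{The quantum Ising ladder}\label{sec:model}

\subsection{The space-time spin representation}

The path integral is an Ising model $\sigma$ on $d$ vertical lines above each integer; see~\cite{BG,CI}. We consider it on planar domains, cylinders and tori, with free boundary conditions, and we allow $h$ to depend on the position. Write $D\le D'$ if $D$ is obtained from $D'$ by removing parts or by increasing $h$.

This model is a limit of finite classical ferromagnets. It therefore satisfies the inequalities of Griffiths, Ginibre, Messager--Miracle-Sol\'e and Simon--Lieb, and the Gaussian bound on $n$-point functions. Let $h_c\in(0,\infty)$ be the infimum of the fields at which the free state has finite susceptibility. By the Simon--Lieb inequality, correlations decay exponentially for $h>h_c$. At $h_c$ the susceptibility is infinite, and the total correlation between the centre and the boundary of any free box or strip is bounded below.

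Suppose that $D$ is symmetric under a reflection $\theta$ and that $a,b$ lie in one half $D_+$. Then
\begin{equation}\label{eq:half}
\av{\sigma_a\sigma_b}_D-\av{\sigma_a\sigma_{\theta b}}_D\le\av{\sigma_a\sigma_b}_{D_+}.
\end{equation}
Indeed, the left side is the mean covariance of $\sigma_a$ and $\sigma_b$ given the spins on the mirror. By~\cite{DSS}, a covariance in an arbitrary external field is at most the zero-field correlation.

The partition function of the torus $(L,\beta)$ is $\Tr e^{-\beta H_L}=\Tr\T_\beta^L$. Here $\T_\beta$ acts on functions of the trajectory of one column. It is positive and trace class because $J$ is positive semi-definite. We call these two formulas the \emph{time channel} and the \emph{space channel}. \textbf{All arguments below remain valid when the two directions are exchanged}, and a prime denotes the exchanged quantity. We ignore rounding to the lattice. Changing the leg of a spin changes its correlations by a bounded factor, so we omit legs from the notation.

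\subsection{Random currents}

The odd part $\eta$ of a random current with source set $A$ is a disjoint union of simple \emph{loops} and of \emph{strands} pairing the sources. Under $\bP^{A,B}$, the currents $\eta_1,\eta_2$ are independent with sources $A,B$. Cut the vertical lines at an independent Poisson process of rate $4h$. The \emph{double current} $\n$ is the union of $\eta_1$, $\eta_2$ and the resulting segments, together with the data of $\eta_1+\eta_2$ modulo $2$.

Let $\chi$ be a $\pm1$-valued character on the homology of $D$. Let $Z^\chi$ be the partition function with the couplings reversed along a corresponding disorder line, and set $r_\chi=Z^\chi/Z$. A cycle is \emph{$\chi$-odd} if $\chi=-1$ on it. We use the following standard facts~\cite{Aiz,ADTW,BG,CI,GJ}.

\begin{itemize}
\item[(C1)] \emph{Switching.} Given $\n$, the current $\eta_1$ is uniform among the subgraphs of $\n$ with its sources. Moreover
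\[
\av{\sigma_A}\av{\sigma_B}\bE^{A,B}[F(\n)]=\av{\sigma_{A\triangle B}}\bE^{A\triangle B,\emptyset}[F(\n);\ B\text{ can be paired in }\n].
\]
One current may live on a larger domain, and pairings are then taken in the smaller one.
\item[(C2)] Adding independent Poisson bridges and segments to a sourceless $\eta$ gives the FK configuration $\omega$. Given $\omega$, the current $\eta$ is a uniform even subgraph. With two sources one obtains $\omega$ conditioned to connect them. For every $A$,
\[
r_\chi=\bP[\omega\text{ has no $\chi$-odd cycle}]=\bP^{A,\emptyset}[\n\text{ has no $\chi$-odd cycle}].
\]
Hence $r_\chi$ decreases with $D$, and $r_{\chi\chi'}\ge r_\chi r_{\chi'}$.
\item[(C3)] After the strands and some loops are explored, the rest of $\eta$ is a sourceless current on the complement. The weight of a given strand or loop decreases when $D$ is enlarged away from it. Strands from $a$ to $b$ that pass near $z$ have total weight at most $C\av{\sigma_a\sigma_z}\av{\sigma_z\sigma_b}$.
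\end{itemize}
By (C2) and (C3), the number $N$ of $\chi$-odd loops satisfies
\begin{equation}\label{eq:tail}
\bP[N>k\mid N\ge k]\le1-\sqrt{r_\chi}.
\end{equation}

\subsection{Double covers}

Let $\tilde Z$ be the partition function of the double cover defined by $\chi$.

\begin{lem}\label{lem:cover}
The sourceless current on the cover, with total mass $\tilde Z$, is obtained as follows. Sample $\n$ with total mass $Z^2$, keep it if $\eta_1+\eta_2$ is $\chi$-even in each cluster, and lift it uniformly. Two lifts differ by the full preimage of an even subgraph of $\n$. Consequently, if $\tilde v,\tilde v'$ are the two lifts of $v$,
\begin{equation}\label{eq:cover}
r_\chi Z^2\le\tilde Z\le Z^2,\qquad
r_\chi\av{\sigma_u\sigma_v}\le\av{\sigma_{\tilde u}\sigma_{\tilde v}}+\av{\sigma_{\tilde u}\sigma_{\tilde v'}}\le r_\chi^{-1}\av{\sigma_u\sigma_v}.
\end{equation}
\end{lem}

\begin{proof}
On a finite graph, a current on the cover is a multigraph on the base with one of two lifts chosen for each edge. The parity constraints form an affine system over $\Z/2$. Its linear part is the same as for the trivial cover, and it is solvable exactly under the stated condition. With sources $u,v$, the condition concerns only the other clusters, since the cluster of $u$ selects the lift of $v$. In both cases the condition has probability at least $r_\chi$, by (C2).
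\end{proof}

\section{Results}\label{sec:results}

Take $h=h_c$. Let $\Omega_L$ be the ground state of $H_L$. Let $\Omega_L'$ be the lowest state that is odd under the global spin flip, and let $\Delta_L$ be the difference of their energies. Set $\rho_{L,i}=|\av{\Omega_L',\sigma^{(3)}_{0,i}\Omega_L}|$. For $z=x+\mathrm it\in\mathbb C/2\pi\Z$, let $\sigma_{L,i}(z)$ be the spin on leg $i$ at site $\lfloor Lx/2\pi\rfloor$ and imaginary time $t/(8\Delta_L)$.

\begin{thm}\label{thm:main}
Consider any ladder. Let $z_1,\dots,z_n$ have distinct imaginary parts or distinct real parts. For any legs $i_1,\dots,i_n$, the ground-state correlations satisfy
\[
\Big\langle\prod_{r=1}^n\frac{\sigma_{L,i_r}(z_r)}{\rho_{L,i_r}}\Big\rangle
\underset{L\to\infty}{\longrightarrow}
\Big(2^{-n/2}\sum_{\substack{\mu\in\{\pm1\}^n\\ \sum\mu_r=0}}\ \prod_{r<m}\Big|2\sin\frac{z_r-z_m}2\Big|^{\mu_r\mu_m/2}\Big)^{1/2}.
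\]
Moreover $\Delta_{\lambda L}/\Delta_L\to\lambda^{-1}$ and $\rho_{\lambda L,i}/\rho_{L,i}\to\lambda^{-1/8}$ for every $\lambda>0$. In particular $\Delta_L=L^{-1+o(1)}$ and $\rho_{L,i}=L^{-1/8+o(1)}$.
\end{thm}

The limit is the full-plane Ising correlation, transported by $z\mapsto e^{\mathrm iz}$ with covariance exponent $1/8$. By the Perron--Frobenius theorem, $\Omega_L$ and $\Omega_L'$ are invariant under the symmetries of the ladder. This gives the following special case.

\begin{cor}
For every $S\in\frac12\mathbb N$, $S>0$, the conclusion of Theorem~\ref{thm:main} holds for the operator $S^{(3)}$ in the critical spin-$S$ transverse-field Ising chain.
\end{cor}

An intermediate step is the identification of the spectrum.

\begin{thm}\label{thm:spec}
The excitation energies of $H_L$, divided by $8\Delta_L$, converge with multiplicities. In the even sector the limits are $\sum_{k\in I}|k|$, where $I\subset\Z+\frac12$ is finite of even size. In the odd sector they are $\frac18+\sum_{k\in I}|k|$, where $I\subset\Z\setminus\{0\}$ is finite.
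\end{thm}

The units of time and of spin are fixed by $\Delta_L$ and $\rho_{L,i}$. We do not prove that $L\Delta_L$ or $L^{1/8}\rho_{L,i}$ converges, and we do not treat general planar domains.

\section{Emergent planarity}\label{sec:planar}

Two sets \emph{meet} if their projections to the plane intersect. They may then still be disjoint.

\subsection{Gluing}

A \emph{box} consists of two adjacent columns over a time interval $[k,k+2]$, $k\in\Z$. It is \emph{full} if its lines are uncut and are all joined inside it. A random configuration is \emph{tolerant} if, given the outside, each box is full with probability at least $c>0$. Given $\eta_1$, both $\omega$ and $\n$ are tolerant. For $\n$, this holds because the admissible fillings have bounded total weight, and full fillings exist for all prescribed parities.

\begin{lem}\label{lem:glue}
Let $\Gamma$ be a fixed union of $k$ connected sets and let $\xi\supset\Gamma$ be tolerant. Let $\mathcal A_0$ be the event that $\xi$ contains a walk on which $\chi$ has a given value, the walk being either closed or between two given points. Let $\mathcal A_j$ be the event that $\mathcal A_0$ can be realized by filling $j$ boxes that meet $\Gamma$. Then $\bP[\mathcal A_j]\le C_{j,k}\bP[\mathcal A_0]$.
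\end{lem}

\begin{proof}
Call a box meeting $\Gamma$ pivotal if $\mathcal A_{j-1}$ holds when the box is filled, and fails when everything but $\Gamma$ is removed from it. This depends only on the outside of the box. On $\mathcal A_j\setminus\mathcal A_{j-1}$ some box is pivotal. So $c\,\bP[\mathcal A_j\setminus\mathcal A_{j-1}]$ is at most the expected number of full pivotal boxes.

This number vanishes off $\mathcal A_{j-1}$. On $\mathcal A_{j-1}$, lift a witnessing walk to the double cover. For each lifted component of $\Gamma$, reroute the walk along that component between its first and last visits to the component or to a full box attached to it. The new witness needs a bounded number of full boxes meeting $\Gamma$, and only these and their neighbours can be pivotal.
\end{proof}

\begin{lem}\label{lem:cross}
For two curves $\gamma,\gamma'$, let $p(\gamma,\gamma')$ be the probability that a sourceless current has a loop meeting both. If $\gamma,\gamma'$ are the two strands under $\bP^{ab,a'b'}$, then
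\[
\av{\sigma_a\sigma_b}\av{\sigma_{a'}\sigma_{b'}}\,\bE^{ab,a'b'}[p(\gamma,\gamma')]\le C\av{\sigma_a\sigma_{b'}}\av{\sigma_{a'}\sigma_b}.
\]
\end{lem}

\begin{proof}
By (C1), the configurations connecting all four sources have weight at most $\av{\sigma_a\sigma_{b'}}\av{\sigma_{a'}\sigma_b}$. In any other configuration, exchange the two currents on the cluster of $a'$. Both strands are then in $\eta_1$, and $\eta_2$ is sourceless. Given such an $\eta_1$, Lemma~\ref{lem:glue} connects the strands with probability at least $c\,p(\gamma,\gamma')$.
\end{proof}

\subsection{Large cycles at criticality}

Let $\Lambda_r=[-r,r]^2$.

\begin{prop}\label{prop:loops}
There is $c>0$ such that, for every $r$, the free FK configuration at $h_c$ contains with probability at least $c$ a cycle that avoids $\Lambda_r$ and winds an odd number of times around it.
\end{prop}

\begin{proof}
Suppose first that this measure percolates. The infinite cluster is unique, also in the complement of $\Lambda_r$. Two distant points of the horizontal axis, one on each side of $\Lambda_r$, are thus joined off $\Lambda_r$ with probability at least $c$. By reflection and the FKG inequality, they are joined by paths of both parities with probability at least $c^2/4$.

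Suppose now that it does not percolate. Then neither does the wired measure. This is the argument of~\cite{ADS}, in the continuous-time form of~\cite{Bjo}, which uses only switching and the Burton--Keane theorem.

\emph{Step 1: a good scale.} In the strip $[0,L]\times\R$, let $R_L(t)$ and $G_L(t)$ be the correlations of $(0,0)$ with $(0,t)$ and with $(L,t)$. Both decrease in $t>0$. By reflection positivity and~\eqref{eq:half},
\[
G_L\le R_L\le G_L+R_{L/2}.
\]
In the free square $\Lambda_L$, some boundary point has correlation at least $c/L$ with $0$. Exchanging the directions if needed, this point is on the top side for infinitely many $L$. In the strip $[-L,L]\times\R$, some point $(-L,t)$ has correlation at least $c/(1+t^2)$ with $0$. Reflecting and concatenating gives $R_{2L}(T)\ge cT^{-6}$ for $T=2L+2|t|$.

Therefore $R_L(T)T^8/L$ is unbounded. Maximize it over dyadic $L$ and $T\le T_{\max}$, and call the maximizer $(L,4T)$. As $T_{\max}\to\infty$, both $L$ and $T$ tend to infinity. Maximality gives $R_{L/2}(4T)\le\frac12R_L(4T)$ and $R_L(T/2)\le8^8R_L(4T)$. Hence
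\[
G_L(4T)\ge c\varkappa,\qquad\text{where }\varkappa:=R_L(T/2)\ge cT^{-8}.
\]

\emph{Step 2: two diagonals.} Let $z=(L/2,0)$, and take $a=(0,-2T)$, $a_*=(L,2T)$, $b_*=(0,T)$, $b=(L,-T)$. There is no wired percolation. So, outside an event of probability $e^{-c'T}$, only a small fraction of the translates $z+\mathrm is+\Lambda_r$ with $|s|\le T/10$ touch a large FK cluster. The same holds after conditioning on a connection of probability at least $cT^{-8}$. Thus, for most $s$, the strand from $a$ to $a_*$ avoids both $z\pm\mathrm is+\Lambda_r$ with high probability.

Let $D$ be the strip minus $z+\Lambda_r$. Call a left-right path of $D$ \emph{high} if it crosses the downward ray from $z$ an even number of times. By the point symmetry, after shifting $a$ and $a_*$ by one of $\pm s$, their strand is a high path of $D$ with probability at least $1/3$. Do the same for $b_*,b$. By (C3), both families of high strands have weight at least $c\varkappa$ in $D$.

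\emph{Step 3: switching twice.} The two high strands have interlaced endpoints on the double cover of the strip branched at $z$. So they meet on that cover. By Lemma~\ref{lem:glue}, the double currents containing a high path from $a$ to $b$ have weight at least $c\varkappa^2$. Switch to the sources $ab$ and $a_*b_*$. Then either $\eta_1$ has an odd loop with probability at least $c$, and we conclude by (C2), or high strands from $a$ to $b$ have weight at least $c\varkappa$.

In the latter case, take such a strand and the point reflection of an independent copy. On the cover, the endpoints of a lift of the first interlace with those of \emph{both} lifts of the second. Two gluings therefore produce an odd cycle and connect the four sources. The four-point function is at most $3\varkappa^2$. By (C1) and (C2), $1-r_\chi(D)\ge c$ for the winding character $\chi$, with $c$ independent of $r$.
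\end{proof}

\subsection{Curves that meet are connected}

\begin{prop}\label{prop:planar}
For every $\epsilon>0$ there are $R$ and $\delta>0$ with the following property. Let $D$ contain $\Lambda_R$, with $|h-h_c|\le\delta$ there. Let $\xi$ be a sourceless current on $D$ together with the uncut segments. Then any two fixed paths from $\Lambda_1$ to $\partial\Lambda_R$ are joined by $\xi$ inside $\Lambda_R$ with probability at least $1-\epsilon$.
\end{prop}

\begin{proof}
Consider first the free infinite-volume current at $h_c$, which is mixing. If $\xi$ percolates, its infinite cluster is unique by the Burton--Keane argument. By mixing, this cluster hits both paths with high probability, uniformly in the paths. The claim follows.

Otherwise $\eta$ consists of finite loops. Adding an odd cycle of $\omega$ to $\eta$ preserves its law, and one of the two configurations has an odd loop touching that cycle. By Proposition~\ref{prop:loops} and ergodicity, infinitely many loops wind oddly around the origin. Each large one meets both paths. By Lemma~\ref{lem:glue}, the paths are joined in each sufficiently thick annulus with probability at least $c$. Widely separated annuli are nearly independent: given the loops leaving a large box, the rest is a free current on a large domain. This proves the claim for the free current, with any fixed box in place of $\Lambda_1$.

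Now switch a wired current with sources $u,v$ against a free current in a large box. The wired and free values of $\av{\sigma_u\sigma_v}$ differ by at most the probability that the strands from $u$ and $v$ reach the boundary without being joined. We have just shown that this tends to $0$. So the free and wired FK measures coincide at $h_c$. By monotonicity, the local law of $\omega$ in $D$ tends to the free one as $R\to\infty$ and then $\delta\to0$. The same holds for $\xi$, whose local probabilities are expectations of even local functions of the spins.
\end{proof}

We use this as in~\cite{ADTW}. Under $\bP^{A,\emptyset}$, choose from $\eta_1$ alone a tight number of points where two long curves of $\eta_1$ meet. Since $\eta_2$ is independent of $\eta_1$, with high probability the curves are locally connected in $\n$ at all these points. We refer to this as \emph{planarity}.

\section{Disorder insertion on tori}\label{sec:tori}

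Let $Z^x,Z^t,Z^{xt}$ be the partition functions that are antiperiodic in the indicated directions, and let $r_x,r_t,r_{xt}$ be their ratios to $Z$. The traces of $e^{-\beta H}$ over the even and odd states of the periodic and antiperiodic chains are
\[
E,O=\tfrac12(Z\pm Z^t),\qquad \bar E,\bar O=\tfrac12(Z^x\pm Z^{xt}).
\]
Set
\[
P_1=E+\bar O,\qquad P_2=E-\bar O,\qquad P_3=\bar E+O,\qquad P_4=\bar E-O.
\]
Exchanging the directions fixes $P_1$, $P_4$ and $O-\bar O$, and swaps $P_2$ with $P_3$. From (C2) and $\bar O,\bar O'\ge0$ we get
\begin{equation}\label{eq:gks}
r_xr_t\le r_{xt}\le\min(r_x,r_t).
\end{equation}
The first inequality reads $E\bar O\le\bar EO$. A superscript $(2)$ refers to the torus $(L,2\beta)$.

\subsection{Doubling identities}

\begin{prop}\label{prop:double}
We always have $(Z^t)^{(2)}\le ZZ^t$. If $L,\beta\to\infty$ and $h\to h_c$ while $r_{xt}$ stays bounded below, then
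\begin{equation}\label{eq:double}
P_2^{(2)}=P_1P_2+o(Z^2),\qquad P_4^{(2)}=P_3P_4+o(Z^2).
\end{equation}
\end{prop}

\begin{proof}
Write $[\cdot]$ for homology modulo $2$, and let $\mathcal C$ be the group of classes of cycles of $\n$. For a character $\xi$, put $s_\xi(0)=1$ and $s_\xi(c)=-\xi(c)$ for $c\neq0$. The four $P_j$ are the quantities $P_\xi=Z\,\bE[s_\xi([\eta])]$. We have $s_\xi(c+c')=s_\xi(c)s_\xi(c')(-1)^{c\cdot c'}$, where the dot is the intersection form.

Let $\chi$ be the parity of the winding in time. Averaging over $[\eta_1]\in\mathcal C$ gives
\[
P_\xi P_{\xi\chi}=Z^2\,\bE\big[s_\xi([\n]);\mathcal K\big],\qquad
\mathcal K=\{\chi(c)=(-1)^{c\cdot[\n]}\text{ for all }c\in\mathcal C\},
\]
where $[\n]=[\eta_1+\eta_2]$. On the cover, adding the preimage of $c$ to a lift $\tilde\n$ multiplies $s_\xi([\tilde\n])$ by $\chi(c)(-1)^{c\cdot[\n]}$. So Lemma~\ref{lem:cover} gives
\[
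P_\xi^{(2)}=Z^2\,\bE\big[s_\xi([\tilde\n]);\mathcal K,\ \n\text{ lifts}\big].
\]
The same averaging shows that only configurations without $\chi$-odd cycles contribute to $(Z^t)^{(2)}$. This is the first claim.

If $[\n]\ne0$, the two signs agree. The two integrands can thus differ only in the following cases.

(i) \emph{$\mathcal K$ holds and $\n$ does not lift.} Then two distinct clusters carry classes with odd intersection. Given $\n$, with probability at least $1/16$, the current $\eta_1$ has two loops with odd intersection in distinct clusters. The number of loops with non-zero class is tight by~\eqref{eq:tail}. By planarity, this case has probability $o(1)$.

(ii) \emph{$\chi=1$ on $\mathcal C$, and $[\tilde\n]$ is the class $\tilde t$ of the doubled time cycle.} Given $\n$, the lift of $\eta_1$ has class $\tilde t$ with probability at least $1/4$. There are then two possibilities.
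\begin{itemize}
\item One loop lifts to the class $\tilde t$. Its integer class is $2w$ with $\chi(w)=-1$. A plane curve of period $2w$ meets its translate by $w$, since the two have the same extent transverse to $w$. So the two lifts of the loop meet.
\item Two loops lift to the two other non-zero classes. Then a lift of one meets both lifts of the other.
\end{itemize}
Local connections at these one or two points would create a $\chi$-odd cycle. By planarity, this case also has probability $o(1)$.
\end{proof}

Adding and subtracting the identities~\eqref{eq:double}, and using the first claim, we get
\begin{equation}\label{eq:prop}
(Z^{xt})^{(2)}\ge Z^xZ^{xt}-o(Z^2),\qquad (O-\bar O)^{(2)}\ge O^2-\bar O^2-o(Z^2).
\end{equation}
Call a sequence of tori \emph{regular} if $Z^{xt}/Z$ and $(O-\bar O)/Z$ are bounded below. By~\eqref{eq:prop}, doubling either period preserves regularity.

\subsection{Finite-size criteria}

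The next lemma uses the purity bootstrap from the proof of the Haldane gap~\cite{OAI2}; see also~\cite{Gro}.

\begin{lem}\label{lem:crit}
There is $\epsilon_0>0$ such that the following hold.

(a) At $h_c$, no torus has $r_x,r_t\ge1-\epsilon_0$.

(b) Let $h\ge h_c$. Suppose that the doubling identities, in both directions, hold on $(L,\beta)$ and $(L,2\beta)$ with errors at most $\epsilon_0Z^2$. Then $\max(r_x,r_t)>\epsilon_0$ on $(L,\beta)$.
\end{lem}

\begin{proof}
Let $Y$ be a trace of powers of a positive operator in both channels. Put
\[
u(L,\beta)=\log\frac{Y(L,\beta)^2}{Y(L,2\beta)},\qquad w(L,\beta)=\log\frac{Y(L,\beta)^2}{Y(2L,\beta)}.
\]
These are non-negative, and $u(2L,\beta)+2w(L,\beta)=w(L,2\beta)+2u(L,\beta)$. When $u(L,\beta)$ is small, one eigenvalue dominates and $u(L,2\beta)\le Cu(L,\beta)^2$. The same holds for $w$.

Suppose that $u(L,\beta)$ and $w(L,2\beta)$ are at most a small $\epsilon$. The identity gives $u(2L,\beta)\le3\epsilon$, so $u(2L,2\beta)\le C\epsilon^2$. It then gives $w(L,4\beta)\le3\epsilon$, so $w(2L,4\beta)\le C\epsilon^2$. By iteration, both quantities decay exponentially in the size of the torus.

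For (a), take $Y=Z$. Lemma~\ref{lem:cover} shows that $u(L,\beta)$ is small, that $r_x^{(2)}$ is close to $1$, and hence that $w(L,2\beta)$ is small. Both channels then have a uniform gap along a sequence of sizes. The susceptibility is therefore finite, which is false at $h_c$.

For (b), take $Y=E+\bar E=E'+\bar E'$. If $r_x,r_t\le\epsilon_0$, then $Y,P_1,P_2,P_3,-P_4$ all equal $(\frac12+O(\epsilon_0))Z$. Up to relative errors $O(\epsilon_0)$,
\[
Y^{(2)}\ge P_2^{(2)}=Z^2/4,\qquad Y(2L,2\beta)\ge(P_1P_3)^{(2)}\ge|P_2P_4|^{(2)}=Z^4/16.
\]
So the bootstrap starts. By continuity it also starts at some $h>h_c$. But there $Y\sim2Z$ on large tori, so that $u\ge\log2-o(1)$, a contradiction.
\end{proof}

\subsection{Scaling limits}

\begin{prop}\label{prop:limit}
Take $h=h_c$ and subtract the bulk energy from $H_L$. There is a function $T(L)$ with $c\lambda^c\le T(\lambda L)/T(L)\le C\lambda^C$ for $\lambda\ge1$, and with the following property. Every sequence $L\to\infty$ has a subsequence along which the partition functions of the tori $(\ell L,\beta T(L))$ converge for all $\ell,\beta>0$, as do the rescaled spectra in both channels.

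In each such limit, \eqref{eq:double} is exact, $P_4=0$ and $r_{xt}>0$. The lowest states in $E$ and $O$ are simple. Call their energies $-A(\ell)\le0$ and $B(\ell)$. Then $\Delta(\ell)=A+B$ is of order $T(L)/T(\ell L)$, and all excitation energies in $P_1$ are at least $2\Delta$. Writing $P_1=e^{\beta A(\ell)+\phi(\ell,\beta)}$, we have $B(\ell)=\sum_{j\ge0}A(2^j\ell)$ and
\begin{equation}\label{eq:P23}
\log P_2=\beta A-\sum_{j\ge0}\phi(\ell,2^j\beta),\qquad
\log P_3=\log2-\beta B+\sum_{j\ge1}\phi(2^{-j}\ell,\beta).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a regular torus at each scale.} Among the $\beta$ for which $r_x=r_t$, let $T(L)$ maximize the common value $r$. Since $r_t\to0$ as $L\to\infty$ for bounded $\beta$, we have $T(L)\to\infty$. Lemma~\ref{lem:crit}(a) gives $r\le1-\epsilon_0$.

We claim that $r\ge\epsilon_0$ for large $L$. For fixed $h_1>h_c$, exponential decay shows that all tori with $r_x=r_t$ have $r\to1$. The zero set of $r_x-r_t$ in the $(h,\beta)$ plane contains a continuum from $h=h_c$ to $h=h_1$. If the claim failed, we would thus find tori with $r_x=r_t=\epsilon_0$ and $h\downarrow h_c$. This contradicts~\eqref{eq:double}, \eqref{eq:prop} and Lemma~\ref{lem:crit}(b). By~\eqref{eq:gks}, the tori $(L,T(L))$ are regular.

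\emph{Step 2: limits for $\ell,\beta>1$.} For now, shift the energy density so that $Z=1$ at $(1,1)$. By~\eqref{eq:cover} and regularity, $Z$ is of order one at all dyadic points. The traces are convex in the variable of their channel, so limits exist on $(1,\infty)^2$. They are Dirichlet series with integer coefficients in each variable. By analyticity $r_{xt}>0$ on a dense set, so~\eqref{eq:double} holds everywhere.

Fix $\ell$. The function $P_2(\ell,\cdot)$ is not zero, since $P_2(\ell,2)=\bar E'+O'>0$. Compare the leading terms of $P_2^{(2)}=P_1P_2$ as $\beta\to\infty$. They show that the lowest level of $P_1$ is simple; it belongs to $E$. By $r_{xt}\le r_t$, at most one state of $O$ or $\bar E$ has this energy. A state of $\bar E$ would give $r_x,r_t\to1$, and a state of $O$ would give $r_x,r_t\to0$. Lemma~\ref{lem:crit} excludes both. So $O/E$ and $\bar E/E$ decay exponentially in $\beta$. The same holds in the other channel.

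\emph{Step 3: the function $T$.} By Step 2, $T(\ell L)/T(L)$ is bounded for $2\le\ell\le4$. Suppose that $T(L')/T(L)$ stays bounded while $L'/L\to\infty$. By doubling $L'$, we may assume that this ratio tends to some $\beta\ge4$. Regularity of $(L',T(L'))$ then contradicts Step 2 in the space channel. These two facts give the power bounds on $T$, and hence limits on $(0,\infty)^2$.

Under doubling, $\log Z/\text{area}$ decreases by $O(1/\text{area})$ along regular tori. So $0\le\log Z\le C$ at $(L,T(L))$ once the true bulk energy is subtracted. In particular $A\ge0$ and $A(\infty)=0$. Let $\Delta$ and $W$ be the gaps of $O$ and $\bar E$ above the ground state. They are at least of order $T(L)/T(\ell L)$ by Step 2, and at most of that order by regularity of two successive covers.

\emph{Step 4: $P_4=0$.} Suppose that $P_4(\ell,\cdot)\ne0$. The leading terms of $P_4^{(2)}=P_3P_4$ show that the lowest level of $P_3$ is simple. So $m=|\Delta-W|>0$, and $1-|P_4/P_3|\asymp e^{-\beta m}$. Doubling $\ell$ multiplies $P_4/P_3$ by $P_2/P_1$, which is $1-O(e^{-\beta(\Delta+W)})$ by~\eqref{eq:gks}. Hence $m(2\ell)=m(\ell)$. This is impossible, since $\Delta,W\to0$ as $\ell\to\infty$.

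\emph{Step 5.} We now have $\bar O\le O^2/E$. By Proposition~\ref{prop:double},
\[
O^2-O^{(2)}\le E^2-E^{(2)}=\bar O^2-\bar O^{(2)}\le O^4/E^2 .
\]
This gives the gap $2\Delta$ in $P_1$ and the simplicity of the lowest state of $O$. By compactness, the gap above that state is at least $c\Delta$. Iterating $P_2^{(2)}=P_1P_2$ towards $\beta=\infty$, and $P_3(2\ell,\beta)=P_1P_3$ towards $\ell=0$, gives~\eqref{eq:P23}. It also gives $B(2\ell)=B(\ell)-A(\ell)$. Finally, $r_t=0$ would force $E=O=\bar E=\bar O$ and thus $P_2=0$. So $r_t>0$, and likewise $r_x>0$.
\end{proof}

From now on we measure space in units of $L$ and time in units of $T(L)$, along such a subsequence. Let $\tau(\ell)$ be the time scale $T(\ell L)/T(L)$. Constants may depend on the aspect ratio $\beta/\tau(\ell)$, but by compactness not on the scale.

\section{Estimates on cylinders}\label{sec:cyl}

The cylinder $(\ell,\beta)$ is periodic in time and has a critical part of width $\ell$. On each side we attach a \emph{wall} of $w=M\log L$ columns with field $h_c+\delta$, ending in a free boundary. The walls keep meeting points away from the boundary, where Proposition~\ref{prop:planar} does not apply. We take $M=M(\delta)$ so large that correlations over distance $w$ in a wall are smaller than a high power of $1/L$. The final constants will not depend on $\delta$, so we may let $\delta\to0$ slowly.

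In the \emph{closed} (space) channel, the partition function is $\av{F,\T^\ell F}$ for a boundary vector $F$. In the \emph{open} (time) channel it is a trace. When the open ground energy is set to zero, this trace is at most $1/r_t$, by~\eqref{eq:cover}. By monotonicity, $r_t$ and the energy of odd states are at least as large as on the torus of the same total width.

\subsection{Bulk spins}

Let $S(z)$ be the two-point function on a torus, and let $\rho^2$ be the value of $S(\frac12,0)$ on the torus $(1,1)$.

\begin{lem}\label{lem:bulk}
On the torus $(\ell,\beta)$, we have $S(z)\le C\rho^2/|z|$ and $S(\ell/2,0)\asymp S(0,\beta/2)\asymp\rho^2$. On a cylinder, two points at equal times and at a given distance have correlation at least $c\rho^2$ if they are far enough from the walls.
\end{lem}

\begin{proof}
Let $m$ be even and $e=(\ell/m,0)$. Fix a homology class modulo $2$ that the strand from $u$ to $u+e$ takes with probability at least $1/4$. With probability at least $c$, a sourceless current has a $t$-odd loop. This loop crosses each horizontal circle an odd number of times. So it crosses one of the $m$ steps $[u+je,u+(j+1)e]$ oddly, and another one evenly. Thus, for some $j$, it meets every strand of the fixed class between these two points.

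Apply Lemma~\ref{lem:cross} to two such pairs at time distance $\beta/2$, and average over their positions. Reflection positivity gives $S(x,t)\le\min(S(x,0),S(0,t))$, and we obtain $S(\ell/m,0)\le CmS(0,\beta/2)$. Together with its exchanged version, this proves the bounds on a single torus. Tori related by doubling are compared by~\eqref{eq:cover}. For intermediate periods, note that $Z\,S(0,\beta/2)=\|e^{-\beta H/4}\sigma e^{-\beta H/4}\|_{\rm HS}^2$ is monotone in $\beta$ when the ground energy is zero.

Next, $\prod_jr_x(2^j,\beta)>0$. By~\eqref{eq:cover}, the correlations on the infinite cylinder at the distances $j+\frac12$ therefore sum to at least $c\rho^2$. They are log-convex and decay exponentially, so they are at least $c\rho^2$ at every fixed distance. The same lower bound holds on long tori. Now apply~\eqref{eq:half} on the torus of length $2\ell$. The reflected term is at most $C\rho^2e^{-c|u-\theta v|}$, which proves the last claim.
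\end{proof}

\subsection{Loops have bounded width}

\begin{lem}\label{lem:width}
Fix $\beta$. There is $K$ such that every critical slab of width $K$ in a cylinder contains a $t$-odd loop with probability at least $c$. Moreover, let $\Omega$ be the top eigenvector of $\T$, and normalize its eigenvalue to $1$. Then $\av{F,\T^\ell F}\le2\av{F,\Omega}^2$ for $\ell\ge K$.
\end{lem}

\begin{proof}
\emph{Step 1: some loops are narrower than the torus.} Take a torus $(\ell,\beta)$ with $\ell$ large. By Proposition~\ref{prop:limit}, $1-r_x\asymp r_t\asymp q:=e^{-\ell\Delta'(\beta)}$. Also $Z^{(2)}/Z^2\to0$ as $\ell\to\infty$, because $A'$ is convex, positive and tends to $0$. Let $m$ be an even integer close to $q^{-3/4}$. We claim that with probability at least $c$ there is a $t$-odd loop of horizontal extent less than $\ell(1-1/m)$.

Suppose not. Take one $t$-odd loop of $\eta_1$, and an arc $\alpha$ of it with horizontal displacement $\ell(1-1/m)$. Concatenate $m$ pieces, alternately $\alpha$ and its time reflection. This gives a closed curve that winds $m-1$ times horizontally. Each piece has the same joint law with $\eta_2$ as $\alpha$.

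Consider the double cover in the space direction. By Lemma~\ref{lem:glue} and (C2), the following three statements hold outside an event of probability $Cmq$:
\begin{itemize}
\item no loop of $\eta_2$ is $x$-odd;
\item the two lifts of a loop of $\eta_2$ do not meet;
\item no lifted piece meets both lifts of a loop of $\eta_2$.
\end{itemize}
In the plane, the preimages of the two lifts of a $t$-odd loop then alternate. Our curve crosses at least $m-1$ of them per period, and each piece meets at most one. So every $t$-odd loop of $\eta_2$ meets all the pieces but at most one. By~\eqref{eq:tail}, there are with high probability fewer than $q^{-2/3}\ll m$ such loops. Hence, with high probability, $\alpha$ meets all of them. The same holds with $\eta_1$ and $\eta_2$ exchanged.

Two $t$-odd loops that meet lie in one cluster with high probability. Indeed, exchanging the two currents independently on each cluster would otherwise place both in $\eta_1$ with probability $1/4$, contradicting planarity. So a single cluster contains all $t$-odd loops. Lemma~\ref{lem:cover} then shows that $Z^{(2)}/Z^2$ is nearly $1/2$ or more. This contradiction proves the claim.

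Such a loop avoids a given column with probability at least $1/m$. By (C3) and~\eqref{eq:tail}, the free slab of width $\ell$ has $r_t\le1-c$. So, in any domain containing it, a wide slab contains a $t$-odd FK cycle with high probability.

\emph{Step 2: long crossings are unlikely.} Suppose that, on a long torus, $\eta$ crosses a slab of width $3\ell/5$ with probability above $3/4$. Then with probability at least $1/3$ it crosses both $[0,3\ell/5]$ and $[\ell/2,11\ell/10]$, while $\omega$ has a $t$-odd cycle in each overlap. Four gluings give $1-r_x\ge c$, which is false for large $\ell$. The operator $\T$ has a uniform gap, so the infinite cylinder is close to a long torus and is mixing. There, the probability that $\eta$ crosses a slab thus tends to $0$ with the width of the slab.

\emph{Step 3.} Add a $t$-odd FK cycle to $\eta$, as in Proposition~\ref{prop:planar}. This shows that a $t$-odd loop touches a given wide slab with probability at least $1/3$. By Step 2, it is usually contained in a slab of width $K$. By (C3) and~\eqref{eq:tail}, the bound passes from the infinite cylinder to finite ones.

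Finally, the infinite cylinder is the finite one with extra couplings on the left and on the right. By switching, $\av{F,\Omega}^2/\av{F,\T^\ell F}$ is the probability that the sources created by the extra couplings on the right can be paired inside the finite cylinder. This happens when the current on the infinite cylinder does not cross the critical part.
\end{proof}

\subsection{Boundary spins}

Let $R_{\ell,\beta}(s)$ and $G_{\ell,\beta}(s)$ be the correlations of two boundary spins at time distance $s$, on the same side and on opposite sides.

\begin{lem}\label{lem:bdry}
There are numbers $\gamma(\ell)>0$ with $\gamma(\ell')\asymp\gamma(\ell)$ for $\ell\le\ell'\le2\ell$, such that
\[
G_{\ell,\beta}\le C\gamma(\ell),\qquad \int_0^\beta G_{\ell,\beta}\ge c\gamma(\ell)\tau(\ell),\qquad R_{\ell,\beta}(\beta/2)\le C\gamma(\ell).
\]
Moreover $R_{\ell,\beta}(s)\le C\gamma(\ell)e^{-cs/\tau(\ell)}$ for $\tau(\ell)\le s\le\beta/2$. The constants are uniform for $\beta\ge\tau(\ell)$.
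\end{lem}

\begin{proof}
First let $\beta/\tau(\ell)$ be small, so that $K$ is much smaller than $\ell$. Let $a,b$ be opposite boundary points, and let $u,v$ lie at the same time in the positions $\ell/2\mp K$. Lemmas~\ref{lem:cross} and~\ref{lem:width} give
\[
G_{\ell,\beta}(0)\av{\sigma_u\sigma_v}\le C\av{\sigma_a\sigma_v}\av{\sigma_u\sigma_b}.
\]
Widen the cylinder to $\ell'\in[\ell,\ell+K]$. Move $u$ and $b$ with the right wall, and shift them by $s$ in time. The right side can only increase. By the same two lemmas, it is then at most $CG_{\ell',\beta}(s)\rho^2$. By Lemma~\ref{lem:bulk}, $G_{\ell,\beta}(0)\le CG_{\ell',\beta}(s)$ for all $s$. Conversely, $G_{\ell',\beta}(s)\le G_{\ell',\beta}(0)\le2G_{\ell,\beta}(0)$, by the closed channel and Lemma~\ref{lem:width}.

Restrict the periods to one dyadic family, and let $\gamma(\ell)=G_{\ell,\beta}(0)$ for such a small period $\beta\asymp\tau(\ell)$. The claims on $\gamma$ and $G$ now follow from~\eqref{eq:cover}. They are uniform for large $\beta$ because $\prod_jr_t(\ell,2^j\beta)>0$. All of this holds down to widths of $w$ lattice units.

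Let $X(\ell)=R_{\ell,\beta}(\beta/2)/\gamma(\ell)$, for any fixed order of $\beta/\tau(\ell)$. By~\eqref{eq:half},
\[
R_{\ell,\beta}\le\sum_{j<k}G_{2^{-j}\ell,\beta}+R_{2^{-k}\ell,\beta}.
\]
In the open channel of the last term, one of the two propagating states is odd. Its energy is at least $c/\tau(2^{-k}\ell)$. Therefore
\[
X(\ell)\le C_k+C^ke^{-c2^{ck}}X(2^{-k}\ell).
\]
At $w$ lattice units, $X\le e^{Cw}=L^{CM}$. Iterating with $k$ large in terms of $M$ shows that $X$ is bounded at all lattice widths above $\sqrt L$. Iterating again, with $k$ independent of $M$, gives $X\le C$ at macroscopic widths.

The decay of $R$ follows from the odd gap. Different dyadic families have comparable $\gamma$, since $G\le R$ and the Hilbert--Schmidt norm giving $R_{\ell,\beta}(\beta/2)$ is monotone in $\beta$.
\end{proof}

\section{Fermionic correlators}\label{sec:ferm}

Divide the boundary spins by $\gamma(1)^{1/2}$. In the open channel, let $\Pi$ be the spin flip, and set
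\[
\psi_1=\sigma_{\rm left},\qquad\psi_2=\mathrm i\,\sigma_{\rm right}\Pi .
\]
By Lemma~\ref{lem:bdry}, $e^{-sH}\psi_je^{-sH}$ is bounded in Hilbert--Schmidt norm for each $s>0$. Along a subsequence, the energies, the matrix elements and all correlations at distinct times thus converge. We work in this limit. Let $\psi_j(\varepsilon)$ be the part of $\psi_j$ that raises the energy by $\varepsilon$.

\begin{prop}\label{prop:car}
All anticommutators $\{\psi_i(\varepsilon),\psi_j(\varepsilon')\}$ are scalars.
\end{prop}

\begin{proof}
We check Wick's rule for four fields in the Gibbs state. Take four ordered sources on one side. By (C1), the rule holds up to the weight of the configurations in which the strands $13$ and $24$ lie in different clusters. These strands meet.

Now take sources $a_1<a_2$ on the left and $b_1<b_2$ on the right. Let a minus sign denote the insertion of $\Pi$. The rule reads
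\[
\av{a_1a_2b_1b_2}=\av{a_1a_2}\av{b_1b_2}+\av{a_1b_1}^-\av{a_2b_2}^--\av{a_1b_2}^-\av{a_2b_1}^- .
\]
By (C1), it suffices that with high probability
\[
1=\mathbf 1_{a_1\leftrightarrow a_2}+(-1)^k(\mathbf 1_{a_1\leftrightarrow b_1}-\mathbf 1_{a_1\leftrightarrow b_2}),
\]
where $k$ counts the crossings of time $0$ by $\eta_1+\eta_2$. This can fail only if the sources lie in two left-right clusters and $k$ has the parity that is impossible for two non-meeting paths. Given such an $\n$, the current $\eta_2$ crosses time $0$ evenly with probability at least $1/2$. Then either the two strands meet, or a $t$-odd loop of $\eta_1$ meets both.

In all these cases planarity applies, unless a meeting point is within bounded distance of the boundary. A long loop does not get there, because of the wall. By (C3) and Lemma~\ref{lem:bdry}, two strands visiting the same such point have total weight at most $L^C\gamma(1)^3$, because at least three sources are far from it. This is $o(\gamma(1)^2)$ by the choice of $M$.

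So Wick's rule holds in the limit. By uniqueness of exponential series, it holds for the components $\psi_j(\varepsilon)$. For an anticommutator $X$, it gives $\av{X^*X}=|\av X|^2$. The Gibbs state is faithful, so $X$ is a scalar.
\end{proof}

There is no zero mode, since odd states have positive energy. By cyclicity of the trace~\cite{Gau}, all correlations of $\psi_1,\psi_2$ are Pfaffians, both in $\Tr e^{-\beta H}(\cdot)$ and in $\Tr\Pi e^{-\beta H}(\cdot)$. Their kernels are the antiperiodic, respectively periodic, sums of images of the ground-state kernels $R_\ell(s)$ and $G_\ell(s)$.

\begin{prop}\label{prop:disp}
There are a measure $\nu$ and a function $\kappa(\omega)=\int\log(1+\omega^2/\varepsilon^2)\,d\nu(\varepsilon)$ such that:

(a) $\kappa(\omega)/\omega$ is non-increasing, and $\kappa(1/\beta)\asymp\Delta'(\beta)$;

(b) the space-channel spectrum of $P_1$ contains, with multiplicities, the energies $-A'(\beta)+\sum_{\omega\in I}\kappa(|\omega|)$ for all finite $I\subset\frac\pi\beta(2\Z+1)$;

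(c) $A'(\beta)\ge\int\log(1+e^{-\beta\varepsilon})\,d\nu(\varepsilon)$.
\end{prop}

\begin{proof}
\emph{Total positivity.} Take times $s_1<\dots<s_k$ on the left and $t_1<\dots<t_k$ on the right. Let $\psi'$ be a second, anticommuting copy of the fermions. In cyclic order, form the product of $\psi+\mathrm i\psi'$ at the left points and $\psi-\mathrm i\psi'$ at the right points. By Wick's rule, its expectation is $2^k\det G_\ell(s_i-t_j)$. Reordering the two copies turns it into $\av{\prod(\sigma\pm\sigma')}$, with signs alternating along each side. This is non-negative by Ginibre's inequality.

So $G_\ell$ is an even, integrable, totally positive function. By Schoenberg's theorem~\cite{Sch}, its Fourier transform satisfies
\[
k_\ell(\omega):=\frac1\ell\log\frac{\hat G_\ell(0)}{\hat G_\ell(\omega)}=a_\ell\omega^2+\frac1\ell\sum_n\log\Big(1+\frac{\omega^2}{\varepsilon_n^2}\Big),\qquad a_\ell\ge0.
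\]
The poles of $\hat G_\ell$ are simple, and each $\varepsilon_n$ is the energy of a fermionic mode. So $\prod(1+e^{-\beta\varepsilon_n})$ is at most the open trace, which is at most $1/r_t$. Together with the odd gap, this shows that $\nu_\ell=\ell^{-1}\sum\delta_{\varepsilon_n}$ satisfies $\nu_\ell[0,1/\beta]\le C\Delta'(\beta)$.

\emph{The limit $\ell\to\infty$.} By Lemma~\ref{lem:bdry}, $\hat G_\ell(0)\ge\ell^{-C}$. The spectral weights of $G_\ell$ are bounded in modulus by those of $R_\ell$. Splitting the Fourier integral at $|s|=1$ therefore gives $|\hat G_\ell|\le\ell^C$ on compact subsets of $\{\Re\omega>0\}$. So $\Re k_\ell\ge-o(1)$ there.

At $\omega=e^{\mathrm i\pi/3}/\beta$, only the modes with $\varepsilon_n\le1/\beta$ contribute positively to $\Re k_\ell$. Hence $\Re k_\ell\le C\Delta'(\beta)$ at that point. By Harnack's inequality, a subsequence of $k_\ell$ converges to a function $\kappa$ with $\Re\kappa\ge0$ and $\kappa(1/\beta)\le C\Delta'(\beta)$. By the Schwarz--Pick lemma, $\kappa(\omega)/\omega$ is non-increasing. In particular there is no $\omega^2$ term, and $\kappa$ has the stated form with $\nu=\lim\nu_\ell$.

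\emph{Proof of (b).} In the closed channel, apply $p$ boundary spins to $F$, with the sign $(-1)^p$ as boundary condition in time. These vectors lie in the sectors $E'$ and $\bar O'$. Their scalar products through $\T^\ell$ are the Pfaffians above, multiplied by $\mathcal Z(\ell)=\av{F,\T^\ell F}$.

Wick-order the vectors with respect to the kernel $R_1$. This replaces $R_\ell$ by $R_\ell-R_1$, which is bounded and integrable by~\eqref{eq:half}. We may therefore take Fourier coefficients in the times. For any finite set of positive frequencies in $\frac\pi\beta(2\Z+1)$, we obtain vectors with Gram matrix
\begin{equation}\label{eq:gram}
\mathcal Z(\ell)\bigotimes_\omega\big(M_\ell(\omega)\oplus\hat G_\ell(\omega)\oplus\hat G_\ell(\omega)\big),\qquad
M_\ell=\begin{pmatrix}1&D_\ell\\D_\ell&D_\ell^2+\hat G_\ell^2\end{pmatrix}.
\end{equation}
Here $D_\ell$ is the sine transform of $R_\ell-R_1$, and it grows at most polynomially in $\ell$. The block $M_\ell$ corresponds to inserting neither or both of $\pm\omega$. The scalar blocks correspond to inserting exactly one.

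By Lemma~\ref{lem:width}, $\mathcal Z(\ell)\asymp e^{\ell A'(\beta)}$. Since $\det M_\ell=\hat G_\ell^2$, the eigenvalues of~\eqref{eq:gram} decay at the rates listed in (b). For fixed vectors, such rates are energies of $\T$, with at most their multiplicities. This proves (b). It also gives $\kappa(\pi/\beta)\ge2\Delta'(\beta)$, which completes (a).

\emph{Proof of (c).} Let $E_0(\ell)$ be the open ground energy. Comparing the two channels, the logarithm of the normalized open trace is $\ell A'(\beta)+\beta E_0(\ell)+O_\beta(1)$. This is at most $C\ell\Delta'(\beta)$ for every $\beta$, so $E_0(\ell)\le o(\ell)$. It is also at least $\sum\log(1+e^{-\beta\varepsilon_n})$. Divide by $\ell$.
\end{proof}

Exchanging the directions gives a second dispersion relation $\kappa'(k)$, for the time channel. By (a) and its exchanged version, both $\tau(\ell)/\ell$ and $\ell/\tau(\ell)$ are increasing up to constants. So $\tau(\ell)\asymp\ell$ in the limit. The ratios $\kappa(\omega)/\omega$ and $\kappa'(k)/k$ thus have positive finite limits at $0$ and at $\infty$.

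\section{A modular sum rule}\label{sec:sum}

\begin{prop}\label{prop:sum}
Suppose that, in a scaling limit, statements (b) and (c) of Proposition~\ref{prop:disp} hold in both channels with the same linear dispersion $\omega\mapsto v\omega$, that is, with $d\nu=v\,d\varepsilon/\pi$. Then $v=1$, $A(\ell)=\pi/(12\ell)$, and the energies in (b) form the whole spectrum of $P_1$ in both channels.
\end{prop}

\begin{proof}
Work on the diagonal $\beta=\ell$, and set
\[
a=\ell A(\ell),\qquad\phi=\phi(\ell,\ell),\qquad u=-\beta\partial_\beta\phi,\qquad\Psi=\phi+2\sum_{j\ge1}\phi(\ell,2^j\ell).
\]
These are bounded functions of $\ell$. Equate the two channels for $P_1$ and for its derivative along the diagonal. Do the same for $P_2P_3$, using~\eqref{eq:P23}. This gives
\begin{gather}
a+\phi=a'+\phi',\qquad \frac{d(a+\phi)}{d\log\ell}=a+a'-u-u',\label{eq:s1}\\
3(a+a')\equiv2\log2+\Psi+\Psi'.\label{eq:s2}
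\end{gather}
The sign $\equiv$ means equality after some terms are shifted in $\log\ell$. Namely, $\ell B(\ell)=\sum2^{-j}a(2^j\ell)$ has been replaced by $2a$, and $\phi(2^{-j}\ell,\ell)$ by $\phi(\ell,2^j\ell)$. Consequently
\[
\mathcal F=\tfrac53(a+a')+\tfrac43(u+u')-\Psi-\Psi'-2\log2
\]
has bounded integrals over all intervals of $\log\ell$. We show that $\mathcal F\ge0$.

\emph{A priori bounds.} Let $g=\frac\pi2\max(v,1/v)$. Statement (c) gives $a\ge\pi v/12$. Statement (b) in the other channel gives $a\ge\pi/(12v)$, on letting $\beta\to\infty$. So $a\ge g/6$ and $\ell\Delta\ge g/2$. All excitation energies in $P_1$, multiplied by $\ell$, are therefore at least $g$. Also $4a\le2\ell\Delta\le\pi v$, so $a\le g/2$. With~\eqref{eq:s1}, we get
\[
|\phi-\phi'|\le g/3,\qquad a+a'\ge g/3+|\phi-\phi'|.
\]
Since $P_4=0$, inequality~\eqref{eq:gks} reads $P_1^2\le P_2^2+P_3^2$. By~\eqref{eq:P23}, this implies $e^{-4\phi}+e^{-4\phi'}\ge1$. We may assume that $\phi'\le\phi$, so that $\phi'\le\frac14\log2$.

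Let $\phi_0,u_0,\Psi_0$ be the values for the free spectrum in (b). Thus $\phi_0=2\sum_{m\text{ odd}}\log(1+e^{-m\pi v})$, summed over $m>0$. From $\phi_0\le\phi'$ we get $\pi v\ge2.4$. For $v=1$ the free spectrum satisfies~\eqref{eq:s1} and~\eqref{eq:s2}, by the Jacobi transformation. So $u_0(1)=\pi/12$ and $\Psi_0(1)=\pi/4-\log2$. Since $-1<du_0/dv<0$ for $\pi v\ge2.4$, we have $g-u_0\ge5\pi/12>1.3$.

\emph{The additional states.} Their total weight is $y=e^\phi-e^{\phi_0}\ge0$. The gap gives
\[
u-u_0\ge1.3\,ye^{-\phi},\qquad \Psi-\Psi_0\le\phi-\phi_0+2y\sum_{j\ge1}e^{-(2^j-1)g}\le\phi-\phi_0+2.1\,e^{-g}y.
\]
So $\frac43(u-u_0)-(\Psi-\Psi_0)$ is at least
\[
k(\phi):=1.73\,ye^{-\phi}-(\phi-\phi_0)-2.1\,e^{-g}y.
\]
For $\phi\le\frac14\log2$, the bound $\phi-\phi_0\le y$ gives $k\ge(1.45-1-0.44)y$. For $\frac14\log2\le\phi\le\frac14\log2+g/3$, put $t=e^{-g/3}<0.6$. Then
\[
\frac{dk}{d\phi}+\frac53\ge\frac23+1.45\,t-2.5\,t^2>\frac12.
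\]
In both cases $k(\phi)+k(\phi')+\frac53(\phi-\phi')\ge c(\phi+\phi'-2\phi_0)$. Hence
\begin{equation}\label{eq:F}
\mathcal F\ge2f(v)+c(\phi+\phi'-2\phi_0)+c(a+a'-g/3),
\end{equation}
where $f(v)=\frac5{18}g+\frac43u_0-\Psi_0-\log2$.

\emph{The free part.} We have $f(1)=0$. Write $\frac43u_0-\Psi_0=2\sum_{m\text{ odd}}\mu(m\pi v)$. With $n(x)=1/(e^x+1)$,
\[
\frac{d\mu}{dx}=n(x)\Big(\frac73-\frac43x\big(1-n(x)\big)\Big)+\sum_{j\ge1}2^{j+1}n(2^jx).
\]
For $x\ge2.4$ this lies in $[-0.063,0]$; its minimum is about $-0.0626$, near $x=3.25$. It is also at least $-\frac43xe^{-x}$. So $f$ is strictly decreasing for $v<1$. For $v>1$,
\[
\frac{df}{dv}\ge\frac{5\pi}{36}-2\pi\cdot0.063-0.02>0.
\]
Thus $f(v)>0$ unless $v=1$.

Since the integrals of $\mathcal F$ are bounded, $v=1$ and $\mathcal F$ is integrable. By~\eqref{eq:F}, the deviations of $a,\phi,\Psi$ from their free values are integrable in $\log\ell$, and hence so is that of $u$. We may then integrate~\eqref{eq:s1} and~\eqref{eq:s2} over the whole line, where the shifts and the derivative contribute nothing. This gives $\int\mathcal F=0$, and~\eqref{eq:F} concludes the proof.
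\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Take a scaling limit, and rescale it towards $\ell\to0$ or towards $\ell\to\infty$. This produces new scaling limits, in which (b) and (c) hold with linear dispersions. A change of the time unit makes the two slopes equal and preserves their product. By Proposition~\ref{prop:sum}, the product of $\kappa(\omega)/\omega$ and $\kappa'(\omega)/\omega$ tends to $1$ at both ends. Both factors are non-increasing, so both are constant.

Proposition~\ref{prop:sum} now applies to the original limit and determines $P_1$. Formula~\eqref{eq:P23} gives the other sectors, and $\Delta(\ell)=\pi/(4\ell)$. After division by the gap, the result does not depend on the subsequence. This also proves that $\Delta_{\lambda L}/\Delta_L\to1/\lambda$.
\end{proof}

\section{Derivation of the main theorem}\label{sec:main}

Choose the time unit so that $\kappa(\omega)=\omega$. We compare the limit with the continuum free Majorana theory, for which we use the following classical facts~\cite{Car,DSZ,CHI2}. With free boundary conditions, the boundary spin is the fermion, and its kernels are those of~\eqref{eq:kernels} below. The fermion has a square-root branching, with a singularity of order $\frac12$, at a bulk spin. The correlations of bulk spins on the cylinder are those of Theorem~\ref{thm:main}.

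\subsection{The boundary fermion}

\begin{prop}\label{prop:free}
There is a constant $p>0$ such that
\begin{equation}\label{eq:kernels}
G_\ell(s)=\frac1{2p\ell\cosh(\pi s/2\ell)},\qquad R_\ell(s)=\frac1{2p\ell\sinh(\pi s/2\ell)}.
\end{equation}
The limiting closed-channel spaces are unitarily equivalent to those of the free Majorana theory. The equivalence respects $\T$ and, up to one constant for $P_1$ and one for $P_2$, the boundary vectors. In the open channel the fermions generate the whole space.
\end{prop}

\begin{proof}
In~\eqref{eq:gram}, vectors with different sets of singly inserted frequencies generate orthogonal $\T$-invariant subspaces. The rates found in Proposition~\ref{prop:disp}(b) exhaust the spectrum. So each of these subspaces contains only the energies found in it.

Insert every positive frequency up to $N$ once. The lowest energy $E_N$ of that subspace is simple, and the next is at least $E_N+2N$. Hence
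\begin{equation}\label{eq:filled}
\mathcal Z(\ell)\prod_{0<\omega\le N}\hat G_\ell(\omega)=c_Ne^{-\ell E_N}\big(1+O(e^{-2N\ell})\big).
\end{equation}
Now replace one factor $\hat G_\ell(\omega)$ by $M_\ell(\omega)$. The energies below $E_N+N$ are then $E_N\pm\omega$. Divide by~\eqref{eq:filled} and let $N\to\infty$. A Dirichlet series that decays faster than every exponential vanishes. So, for all $\ell>0$,
\[
M_\ell(\omega)/\hat G_\ell(\omega)=Q_+e^{\omega\ell}+Q_-e^{-\omega\ell}
\]
with positive semi-definite matrices $Q_\pm(\omega)$. This holds for every $\omega>0$, since $\beta$ is arbitrary.

The first entry reads $1/\hat G_\ell=p\cosh\omega\ell+q\sinh\omega\ell$, with $|q(\omega)|\le p(\omega)$. By Lemma~\ref{lem:bdry}, $\hat G_\ell(\omega)/\hat G_\ell(0)=1+O(\ell^2)$ as $\ell\to0$. So $p$ does not depend on $\omega$. Letting $\omega\to0$ gives $\hat G_\ell(0)=1/p$, and the same expansion then gives $q=0$. The other entries show that $D_\ell=\pm p^{-1}\tanh\omega\ell$, up to a term independent of $\ell$. Since $R_\ell(s)$ is non-negative and tends to $0$ as $\ell\to0$, we obtain~\eqref{eq:kernels}.

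Now~\eqref{eq:filled} gives $\mathcal Z(\ell)=c(\beta)e^{\ell A'}\prod_{\omega>0}(1+e^{-2\omega\ell})$. So the Gram matrices are those of the free theory. There the boundary vectors, propagated over any fixed distance, span a dense subspace. As the multiplicities agree, the resulting isometry is onto.

For the sectors $\bar E'$ and $O'$ we use the trace with $\Pi$, whose frequencies lie in $\frac{2\pi}\beta\Z$. The prefactor is $r_t\mathcal Z(\ell)$. It is of order $e^{-\ell B'}$, because $r_t$ is at least its value on the torus. The same argument then applies.

Finally, the open space is the Fock space tensored with a multiplicity space. By the formula for $\mathcal Z$, the normalized trace over the multiplicity space does not depend on $\ell$. It is at most $1/r_t$, which tends to $1$ as $\ell\to0$. So the multiplicity space is trivial.
\end{proof}

\subsection{A Riemann-type problem for the spin field}

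Divide the bulk spin on a given leg by $\rho$. By Lemma~\ref{lem:bulk}, along a subsequence it converges in the closed channel to a form $\sigma$ for which $\T^s\sigma\T^s$ is Hilbert--Schmidt for all $s>0$. This form is non-zero, because the norms for different $s$ are comparable. By Griffiths' inequality, the upper bounds also hold in the twisted sectors and in the open channel. In the open channel they read
\begin{equation}\label{eq:hs}
\|e^{-sH}\sigma e^{-s_0H}\|_{\rm HS}\le C(s_0)\,s^{-1/2}.
\end{equation}

\begin{prop}\label{prop:spin}
Under the equivalence of Proposition~\ref{prop:free}, $\sigma$ is a constant multiple of the spin field of the free Majorana theory.
\end{prop}

\begin{proof}
Place $\sigma$ at time $0$ in the middle of a cylinder $(\ell,\beta)$. Its matrix elements between boundary vectors are correlations with an odd number $n$ of boundary spins. We take the left vector in $E'\oplus\bar O'$ and the right one in $\bar E'\oplus O'$. The other matrix elements follow by symmetry.

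By~\eqref{eq:kernels}, the left boundary field continues in the open channel to
\[
\psi(z)=\sum_{k\in\Z+1/2}\psi_ke^{-\pi kz/\ell},
\]
and $\psi(s+\mathrm i\ell)$ is the right boundary field, up to a fixed phase. All these matrix elements are therefore values of a single antisymmetric function $Y_n(z_1,\dots,z_n)$, the time-ordered trace of $\sigma\psi(z_1)\cdots\psi(z_n)$.

Keep $z_2,\dots,z_n$ on the two boundaries, and vary $z=z_1$. The function has the following properties.
\begin{enumerate}
\item It is meromorphic in $0<\Re z<\beta$ and changes sign under $z\mapsto z+2\mathrm i\ell$. Its poles are simple and lie at the $z_j$ modulo $2\mathrm i\ell$, with residues given by $Y_{n-2}$. This follows from the open channel.
\item It continues across $\Re z=0$, antiperiodically with period $\beta$ for $|\Im z|<\ell/2$, and periodically for $|\Im z-\ell|<\ell/2$. Indeed, the Gram matrices show that a boundary vector propagated over a distance $y<\ell/2$ is meromorphic in each time in a strip of half-width $y$.
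\item Near the points $\pm\mathrm i\ell/2$, it is $O(1/|\Re z|)$. This follows from~\eqref{eq:hs} and from the same bound for $\psi$.
\end{enumerate}
So $Y_n$ is a two-valued function on the torus $\mathbb C/(\beta\Z+2\mathrm i\ell\Z)$, with prescribed monodromy and with branch points at $\pm\mathrm i\ell/2$. By subharmonicity of $\log|Y_n|$, property 3 improves to $O(1/|z\mp\mathrm i\ell/2|)$. The singularities at the branch points thus have order at most $\frac12$.

A non-zero solution $\zeta$ without other poles has a square that is elliptic, with at most two simple poles. So $\zeta$ has exactly one zero, counted relative to the allowed singularities. The ratio of two such solutions is an elliptic function with at most one simple pole, and is therefore constant.

In particular, $Y_1$ is a multiple of its value in the free theory. Subtract that multiple of the free family from $(Y_n)$, and suppose that the difference vanishes for $n-2$ points. For $n$ points it is then proportional to $\zeta$ in each variable, hence symmetric. It is also antisymmetric, so it is zero. The boundary vectors span a dense subspace, and the claim follows.
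\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exchange the directions, so that the closed channel is that of $H_L$. By Proposition~\ref{prop:spin}, the spin on leg $i$ converges to a non-zero multiple of the Majorana spin field. The multiples for different legs have the same sign, by Griffiths' inequality. Dividing by $\rho_{L,i}$ fixes the matrix element between the two lowest states to $1$, which is the normalization in the theorem.

At distinct times, a correlation is the ground-state expectation of a product of operators $e^{-sH}\sigma e^{-s'H}$. These converge in Hilbert--Schmidt norm. The limit does not depend on the subsequence, so the whole sequence converges.

For points with distinct positions, write the correlation on a torus in the space channel. Time translations act continuously on the boundary vectors, and these are dense. So the correlation is equicontinuous in the times. By the gap and the Gaussian bound, the torus approximates the ground state uniformly in $L$ as $\beta\to\infty$. The convergence thus extends to coinciding times.

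It remains to compare different lengths. In the open channel, the operator $\sigma$ does not depend on the period. The fermions generate the whole open space, so the functions $Y_n$ for one period determine $\sigma$. The constant in Proposition~\ref{prop:spin} is therefore the same for all periods. In the free theory, the lowest matrix element of the spin field is proportional to the period to the power $-1/8$. Hence $\rho_{\lambda L,i}/\rho_{L,i}\to\lambda^{-1/8}$.
\end{proof}

\end{document}
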